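# Conformal welding along SLE loops on surfaces of arbitrary topology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ang, Holden and Sun proved that welding two Liouville quantum gravity disks gives a quantum sphere decorated by an independent SLE loop. We extend their theorem to every compact oriented surface and every topological type of simple loop, separating or not. The surfaces have random moduli given by Polyakov's matter–Liouville–ghost measure, and the welding constant does not depend on the topology.

## 1. Introduction

Fix $\gamma\in(0,2)$ and put
$$\kappa=\gamma^2,\qquad Q=\frac\gamma2+\frac2\gamma,\qquad c=25-6Q^2 .$$
Let QS and QD be the laws of the unmarked quantum sphere and quantum disk. Let SLE be Zhan's $\mathrm{SLE}_\kappa$ measure on oriented loops in $\hat{\mathbb C}$ [Zh]. Building on Sheffield's quantum zipper [Sh], Ang, Holden and Sun proved the following.

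**Theorem A** ([AHS, Theorem 1.1]). *For some $C\in(0,\infty)$,*
$$\mathrm{QS}\otimes\mathrm{SLE}=C\int_0^\infty \ell\;\mathrm{Weld}\big(\mathrm{QD}(\ell),\mathrm{QD}(\ell)\big)\,d\ell .$$

### Previous results

- Ang, Cai, Sun and Wu [ACSW] proved the analogue for $\kappa\in(4,8)$. They also computed the constant when the loop measure is normalized as a CLE intensity.
- Baverez and Jego [BJ] gave a new proof on the sphere, which includes $\kappa=4$. They related the Jacobian of the welding map to the ghost system of string theory. Quasi-invariance of the welding homeomorphism is also studied in [FS, Fa].
- Quantum annuli and pairs of pants cut out by CLE loops appear in [ACSW, ACSW2]. The law of the modulus is found for several random annuli in [ARS, DHTY], using exact formulas special to the annulus.

In all these results the welded surface has genus zero. Extending Theorem A to Zhan's loop measure on Riemann surfaces is posed as a problem in [ACSW, §1.5, item 3]. We solve that problem for the parameter range of Theorem A.

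### New results

For a compact oriented surface $S$, possibly with boundary, let
$$\mathrm{QG}_S=\int_{\text{moduli}} \mathrm{gh}(d\Sigma)\;(\det\Delta_\Sigma)^{-c/2}\;\mathrm{LF}_\Sigma(d\phi)$$
be Polyakov's measure on quantum surfaces of type $S$ [Po, DRV, GRV, Re]. Here gh is the ghost measure and LF is the Liouville field. Precise definitions are in Section 2. For the sphere and the disk, $\mathrm{QG}_S$ is a constant multiple of QS and QD respectively.

Let $\mathrm{QG}_S\otimes\mathrm{SLE}$ be obtained by sampling $(\Sigma,\phi)$ from $\mathrm{QG}_S$, and then a loop from the loop measure $\mathrm{SLE}_\Sigma$ of the Riemann surface $\Sigma$. The *type* $[\Gamma]$ of an oriented simple closed curve $\Gamma$ is its orbit under the homeomorphisms of $S$ that preserve the orientation, each component and each boundary circle.

**Theorem 1.** *There is a constant $C_\gamma\in(0,\infty)$, depending only on $\gamma$, with the following property. Let $S$ be any compact oriented surface, $\Gamma$ any oriented simple closed curve in its interior, and $S'$ the surface obtained by cutting $S$ along $\Gamma$. Then*
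$$\big(\mathrm{QG}_S\otimes\mathrm{SLE}\big)\big|_{[\Gamma]}=C_\gamma\int_0^\infty \ell\;\mathrm{Weld}\big(\mathrm{QG}_{S'}(\ell,\ell)\big)\,d\ell .$$
*On the right, the two new boundary circles have quantum length $\ell$ and are welded by quantum length with a uniform twist. The welding exists and is unique almost everywhere.*

Theorem A is the case of the sphere. Theorem 1 also says, for example, that welding the two ends of an annulus gives a torus with a non-contractible SLE loop. Welding two one-holed tori gives a genus-two surface with a separating loop. In each case the joint law of the moduli, the field and the loop is identified.

Write $\Sigma_\eta$ for $\Sigma$ cut along $\eta$. Define the measure on $k$ disjoint loops by
$$\mathrm{SLE}^{(k)}_\Sigma=\mathrm{SLE}_\Sigma(d\eta_1)\,\mathrm{SLE}^{(k-1)}_{\Sigma_{\eta_1}}(d\eta_2,\dots,d\eta_k).$$

**Corollary 2.** *Let $\Gamma=(\Gamma_1,\dots,\Gamma_k)$ be disjoint oriented simple closed curves in $S$, and let $S'$ be the cut surface. Then*
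$$\big(\mathrm{QG}_S\otimes\mathrm{SLE}^{(k)}\big)\big|_{[\Gamma]}=C_\gamma^k\int_{(0,\infty)^k}\mathrm{Weld}\big(\mathrm{QG}_{S'}(\ell_1,\ell_1,\dots,\ell_k,\ell_k)\big)\prod_{i=1}^k\ell_i\,d\ell_i .$$
*In particular, for a pants decomposition, the pieces are independent Polyakov pairs of pants given their boundary lengths, and the twists are independent and uniform.*

We do not treat $\kappa\ge4$, and we make no claim about scaling limits of random maps.

### Method

We transfer Theorem A to $S$ by keeping a neighbourhood of the loop and replacing the rest of the surface. This surgery depends on the loop, so it is a nonlinear change of variables in infinite dimensions. We prove a change-of-variables inequality for the SLE loop measure, modelled on Ramer's theorem for Gaussian measures [Ra]. We then show that its Jacobian equals a ratio of four ghost densities.

The idea that ghosts account for the Jacobian of welding comes from [BJ]. The determinant arguments follow the method of Forman [Fo] and Burghelea–Friedlander–Kappeler [BFK]. Lemma 4 is a form of Segal's gluing axiom; compare [GKRV].

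## 2. Definitions and standard facts

Surfaces are compact and oriented. They may be disconnected, and their components and boundary circles are labelled. A *metric* on a Riemann surface is a conformal metric that extends by reflection to a smooth metric on the double. Vector fields are tangent to the boundary.

Linear algebra is over $\mathbb R$. Determinants of Laplacians are zeta-regularized, and a prime omits zero modes. Other infinite determinants are Fredholm determinants. Maps constructed by uniformization are Borel, and we omit routine measurability checks.

### 2.1 Moduli

We put $n$ distinct ordered interior marks $z_k$ on a surface. We always use enough marks that no Riemann surface of the marked type has a nontrivial automorphism. This is possible because a nontrivial automorphism of a closed surface of genus $g$ has at most $2g+2$ fixed points. By doubling, two marks suffice on a disk.

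The moduli space $\mathcal M_{S,n}$ is then a manifold of dimension $2n-3\chi(S)$. Cutting along a loop does not change this dimension.

A *chart* is a smooth family $(J_\tau)_{\tau\in U}$ of complex structures on a fixed marked surface that gives local coordinates on $\mathcal M_{S,n}$. We take $U$ bounded, with relatively compact image, and $J_\tau$ independent of $\tau$ near the boundary and the marks. Write $\mu_s$ for the Beltrami differential of the variation in direction $s$. We use two standard facts of Teichmüller theory [EE, ES].

**(T1)** Every smooth Beltrami differential is uniquely of the form $\bar\partial v+\mu_s$, with $v$ a vector field vanishing at the marks. The differentials supported in any open set that meets every component span $T\mathcal M_{S,n}$. Hence there are charts in which $J_\tau$ varies only in such a set.

**(T2)** Let $J_e$ depend smoothly on a parameter $e$, be independent of $e$ near the boundary, and equal $J_\tau$ at $e=e_0$. For $e$ near $e_0$ there are unique $\tau_e$ and mark-preserving diffeomorphisms $w_e$ with $J_e=w_e^*J_{\tau_e}$. They are smooth in $e$, jointly with the point of the surface. The Beltrami differential of the first variation of $J_e$ at $e_0$ is $\bar\partial\dot w+\mu_{\dot\tau}$.

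In (T2) the parameter may lie in a Hilbert space, since (T2) follows from (T1) by the inverse function theorem in Hölder spaces.

### 2.2 Polyakov's measure

Let $\Sigma$ be a marked Riemann surface with a metric $g$. We define three factors for connected $\Sigma$ and take products over components in general.

**Matter.** Let $\mathcal D(\Sigma)$ be the determinant of the Dirichlet Laplacian if $\partial\Sigma\ne\emptyset$, and $\det'\Delta/\mathrm{Area}(\Sigma)$ otherwise. Put $Z(\Sigma)=\mathcal D(\Sigma)^{-c/2}$.

**Liouville.** Let $\Delta_N$ be the Neumann Laplacian. Take the mean-zero Gaussian field with covariance $2\pi\Delta_N^{-1}$ and add a constant sampled from Lebesgue measure. Let $\mathrm{FF}_\Sigma$ be the resulting law multiplied by
$$\frac1{2\pi}\Big(\frac{\mathrm{Area}(\Sigma)}{\det'\Delta_N}\Big)^{1/2}.$$
With $\mathcal K_g$ the Gauss curvature and $\phi_\varepsilon$ the circle average, put
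$$\mathrm{LF}_\Sigma(d\phi)=\lim_{\varepsilon\to0}\ e^{-\frac Q{2\pi}\int\mathcal K_g\phi\,dv_g}\prod_k\varepsilon^{\gamma^2/2}e^{\gamma\phi_\varepsilon(z_k)}\;\mathrm{FF}_\Sigma(d\phi).$$
As usual, the limit is given by Girsanov's theorem.

**Ghost.** Use the $L^2(g)$ norms on vector fields and Beltrami differentials. The exact sequence
$$0\to\ker\bar\partial\to\bigoplus_kT_{z_k}\Sigma\to T_\Sigma\mathcal M_{S,n}\to\operatorname{coker}\bar\partial\to0\tag{2.1}$$
induces a volume element on $T_\Sigma\mathcal M_{S,n}$ from the Euclidean volumes of the other three terms. Let $\mathrm{gh}$ be this volume element times $\det'(\bar\partial^*\bar\partial)^{1/2}$.

Replace $(g,\phi)$ by $(e^{2\omega}g,\phi-Q\omega)$, and put $\mathcal S=\frac1{24\pi}\int(|\nabla\omega|^2+2\mathcal K_g\omega)\,dv_g$. The classical anomaly formulas [Po, Al, DP, GRV] say that $Z$, $\mathrm{LF}$ and $\mathrm{gh}$ are multiplied by
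$$e^{c\mathcal S},\qquad e^{(1+6Q^2)\mathcal S}\prod_ke^{-2\omega(z_k)},\qquad e^{-26\mathcal S}\prod_ke^{2\omega(z_k)},\tag{2.2}$$
respectively. There are no boundary terms for our metrics. Therefore
$$\mathrm{QG}_{S,n}=\mathrm{gh}(d\Sigma)\,Z(\Sigma)\,\mathrm{LF}_\Sigma(d\phi)$$
is a measure on marked quantum surfaces that does not depend on the metrics. This invariance holds separately at each point of moduli space.

Adding a mark multiplies gh by $dv_g(z_{n+1})$. By Girsanov's theorem, $\mathrm{QG}_{S,n+1}$ is therefore obtained from $\mathrm{QG}_{S,n}$ by sampling a point from the unnormalized quantum area measure.

For connected $S$, define $\mathrm{QG}_S$ by weighting $\mathrm{QG}_{S,n}$ by $(\text{quantum area})^{-n}$ and forgetting the marks. It does not depend on $n$. By symmetry in the marks, sampling $n$ points from quantum area recovers $\mathrm{QG}_{S,n}$. For disconnected $S$, take the product.

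For the sphere and the disk, $\operatorname{coker}\bar\partial=0$. Then (2.1) says that $\mathrm{QG}_S$ is a constant times the quotient of the unmarked Liouville field by Haar measure on $\mathrm{Aut}(\Sigma)$. The uniform embedding theorem [AHS2, Theorem 1.2] states that QS and QD, embedded using Haar measure, are constant multiples of these Liouville fields. Thus
$$\mathrm{QG}_{\rm sphere}=\mathrm{const}\cdot\mathrm{QS},\qquad \mathrm{QG}_{\rm disk}=\mathrm{const}\cdot\mathrm{QD}.\tag{2.3}$$

### 2.3 Loop measures

A *loop* is an oriented Jordan curve in the interior of a Riemann surface such that the uniformizing maps onto both of its sides are Hölder continuous up to the curve. This condition is local and conformally invariant. SLE is carried by such curves, by [RS, Theorem 5.2] and the chordal resampling property of the SLE loop [Zh].

Loops are removable: a homeomorphism defined near a loop and conformal off it is conformal [JS]. The cut surface $\Sigma_\eta$ has two new boundary circles, $\partial_+$ on the left of $\eta$ and $\partial_-$ on the right.

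A *collar* of $\eta$ is a closed smooth annulus $A$ in whose interior $\eta$ is essential. Choose metrics on $\Sigma$ and $\Sigma_\eta$ that agree outside a compact subset of the interior of $A$, and put
$$\Lambda_\Sigma(\eta,A)=\log\frac{\mathcal D(\Sigma_\eta)\,\mathcal D(A)}{\mathcal D(\Sigma)\,\mathcal D(A_\eta)}.\tag{2.4}$$
The Polyakov–Alvarez formula is local, so this does not depend on the metrics. For collars $A'\subset A$,
$$\Lambda_\Sigma(\eta,A')=\Lambda_\Sigma(\eta,A)+\Lambda_A(\eta,A').\tag{2.5}$$

If the component containing $\eta$ has boundary, then $\Lambda_\Sigma(\eta,A)$ is the mass of Brownian loops that hit $\eta$ and leave $A$, in the Lawler–Werner normalization. To see this, take a thinner collar $A'$. Apply the determinant formula for the mass of loops hitting two disjoint smooth sets [Du, §2] to $A'$ and $A^c$, first in $\Sigma$ and then in $\Sigma_\eta$, and subtract.

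On $\hat{\mathbb C}$, (2.4) is the normalized Brownian loop mass of [FL], up to an additive constant. Indeed, their difference does not depend on $A$, by (2.5). Both quantities become independent of the essential curve $\eta\subset A'$ after adding the mass of loops in $\hat{\mathbb C}\setminus\eta$ that hit $A'$ and leave $A$. So the difference is locally constant on the connected space of Jordan curves.

We use two properties of Zhan's measure; see [Zh, Theorems 4.2 and 5.1] and [ACSW, §1.3].

- The essential loops in a round annulus $\{r_1<|z|<r_2\}$, with $0<r_1<r_2<\infty$, have finite mass.
- The measures $\mathrm{SLE}_A=e^{\frac c2\Lambda_{\hat{\mathbb C}}(\eta,A)}\mathrm{SLE}(d\eta)$, on loops with collar $A$, are preserved by conformal maps between annuli.

On any Riemann surface, define
$$\mathrm{SLE}_\Sigma(d\eta)=e^{-\frac c2\Lambda_\Sigma(\eta,A)}\,\mathrm{SLE}_A(d\eta)\qquad\text{on loops with collar }A.\tag{2.6}$$
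This is consistent by (2.5), and $\mathrm{SLE}_{\hat{\mathbb C}}=\mathrm{SLE}$. It is the extension by conformal restriction of [KS, Zh]. On a closed surface, restriction leaves a multiplicative factor free, and (2.4) fixes that factor.

### 2.4 Welding

Let $\ell_\pm$ be the quantum lengths of $\partial_\pm$, and put $b(\phi)=\log(\ell_+/\ell_-)$. Since $\ell_+\delta(\ell_+-\ell_-)=\delta(b)$, we need the disintegration of LF at $b=0$.

Choose a smooth function $\psi$ supported near $\partial_+$ and equal to $2/\gamma$ on a neighbourhood of $\partial_+$. Then $b(\phi+s\psi)=b(\phi)+s$. Under LF, the coordinate
$$a(\phi)=\langle\nabla\phi,\nabla\psi\rangle/\|\nabla\psi\|^2$$
is Gaussian and independent of $\phi-a\psi$. Its density $p$ depends only on $\psi$ and on the metric and marks in the support of $\psi$. Hence
$$\mathrm{LF}^{b=s}[F]=\mathrm{LF}\big[F(\phi+(s-b)\psi)\;p(a+s-b)\big]\tag{2.7}$$
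is a disintegration over $b$.

This version is weakly continuous in $s$, after localizing the averages of the field on the components. It is therefore independent of $\psi$ and compatible with changes of metric. By Girsanov's theorem it also commutes with adding marks.

The measure $\int_0^\infty\ell\,\mathrm{QG}_{S'}(\ell,\ell)\,d\ell$ is obtained by replacing LF with $\mathrm{LF}^{b=0}$ in the definition of $\mathrm{QG}_{S'}$. For two disks this is the disintegration in Theorem A. For several pairs of boundary circles, use functions $\psi$ with disjoint supports.

When $\ell_+=\ell_-$, the length-preserving gluings $h:\partial_+\to\partial_-$ that produce an oriented surface form a circle. Let $\mathrm{Unif}(dh\mid\phi)$ be the uniform probability measure on it. The operation Weld samples $h$ and glues conformally. As usual in welding statements, the field is recorded on the complement of the loop.

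## 3. Locality of the Liouville and ghost factors

Let $L_0,L_1,R_0,R_1$ be surfaces with metrics, called *pieces*. Each has the same union of circles $\mathcal C$ as part of its boundary, and each is a flat cylinder near $\mathcal C$. Put
$$\Sigma_{ij}=L_i\cup_{\mathcal C}R_j .$$
All marks lie in $R_0$ and $R_1$, and each $\Sigma_{ij}$ has enough marks. We assume $\chi(L_0)=\chi(L_1)$, so the moduli spaces of $\Sigma_{0j}$ and $\Sigma_{1j}$ have the same dimension $d_j$. Vector fields on a piece need not be tangent to $\mathcal C$. For positive numbers $x_{ij}$, write
$$[x]=\frac{x_{00}\,x_{11}}{x_{10}\,x_{01}}.$$

### 3.1 Determinants

Around each mark fix a small coordinate disk and a smooth radial probability density supported in it. Let $\mathrm{av}\,u$ be the list of the corresponding averages of a function or vector field $u$. If $u$ is holomorphic on these disks, then $\mathrm{av}\,u=(u(z_k))_k$.

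We treat two quadratic forms at once:
$$\mathcal E(u)=\|\nabla u\|^2+|\mathrm{av}\,u|^2\ \text{ on functions},\qquad \mathcal E(v)=\|\bar\partial v\|^2+|\mathrm{av}\,v|^2\ \text{ on vector fields}.$$
On $\Sigma_{ij}$ each is equivalent to the squared $H^1$ norm. Let $D_{ij}$ be the associated positive operator. We use the standard identity
$$\det(D+F)=\det D\cdot\det(I+D^{-1}F)\tag{3.1}$$
for a smoothing perturbation $F$ of finite rank.

Let $\mathcal H=H^{1/2}(\mathcal C)$. For a piece $Y$, define the bounded operator $N_Y$ on $\mathcal H$ by
$$\langle N_Yf,f\rangle=\min\{\mathcal E_Y(u):u|_{\mathcal C}=f\}.$$
Then $N_{ij}=N_{L_i}+N_{R_j}$ is positive and invertible.

**Lemma 3.** *The Fourier matrices of $N_{L_0}-N_{L_1}$ and $N_{R_0}-N_{R_1}$ decay exponentially in both indices, and*
$$[\det D]=\frac{\det(N_{10}^{-1}N_{00})}{\det(N_{11}^{-1}N_{01})}=\frac{\det(N_{01}^{-1}N_{00})}{\det(N_{11}^{-1}N_{10})}.$$

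*Proof.* Add $\lambda\|u\|^2$ to the forms, with $\lambda\ge0$. Let $\delta$ be a common width of the flat cylinders.

A Fourier mode $f_k$ on $\mathcal C$ extends into the cylinder as the solution $e^{-m_kx}f_k$ of the Euler–Lagrange equation, where $m_k\ge\sqrt{k^2+\lambda}$ (taking the circles to have length $2\pi$). Cut this solution off between $x=\delta/2$ and $x=\delta$, and call the result $u_k$.

The minimizer on $Y$ is $u_k-w_k$, where $w_k$ is the energy-orthogonal projection of $u_k$ onto the fields vanishing on $\mathcal C$. The function $u_k$ solves the equation except in the cutoff region. Hence $w_k$ has energy norm $O(e^{-\delta m_k/3})$, uniformly in $\lambda$. Now
$$\langle N_Yf_k,f_l\rangle=\mathcal E(u_k,u_l)-\mathcal E(w_k,w_l),$$
and the first term involves only the cylinder. So the two differences have entries $O(e^{-\delta(m_k+m_l)/3})$.

In particular, the differences are trace class and tend to zero in trace norm as $\lambda\to\infty$. The second equality of the lemma follows from multiplicativity of Fredholm determinants.

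Let $F_1(\lambda)$ and $F_2(\lambda)$ be the logarithms of the two sides of the first equality. The operators $N_{ij}$ increase with $\lambda$, so $F_2(\lambda)\to0$ as $\lambda\to\infty$.

Put $\theta(t)=\sum(-1)^{i+j}\operatorname{Tr}e^{-tD_{ij}}$. Without the averaging terms, locality of the heat kernel makes this $O(t^\infty)$ as $t\to0$. Those terms contribute $O(t)$ by Duhamel's formula. Thus
$$F_1(\lambda)=-\int_0^\infty e^{-\lambda t}\theta(t)\frac{dt}t\xrightarrow[\lambda\to\infty]{}0,\qquad F_1''(\lambda)=-\sum(-1)^{i+j}\operatorname{Tr}(D_{ij}+\lambda)^{-2}.$$

Let $\mathcal P_{ij}:\mathcal H\to L^2(\Sigma_{ij})$ be the minimizing extension. It is Hilbert–Schmidt by the description above, and $\partial_\lambda N_{ij}=\mathcal P_{ij}^*\mathcal P_{ij}$. Splitting $H^1$ into minimizers and fields vanishing on $\mathcal C$ gives
$$(D_{ij}+\lambda)^{-1}=(D_{L_i}+\lambda)^{-1}\oplus(D_{R_j}+\lambda)^{-1}+\mathcal P_{ij}N_{ij}^{-1}\mathcal P_{ij}^*,$$
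where $D_Y$ has Dirichlet conditions on $\mathcal C$.

Regard these operators as acting on the sum of the $L^2$ spaces of the four pieces. The Dirichlet terms cancel in the alternating sum, so
$$\operatorname{Tr}\sum(-1)^{i+j}(D_{ij}+\lambda)^{-1}=\sum(-1)^{i+j}\operatorname{Tr}(N_{ij}^{-1}\partial_\lambda N_{ij})=F_2'(\lambda).$$
Differentiating gives $F_1''=F_2''$. So $F_1-F_2$ is affine and tends to zero at infinity, and hence vanishes. ∎

### 3.2 The Liouville field

**Lemma 4.** *There is a kernel $\mathsf k(f,\cdot)$, from distributions $f$ on $\mathcal C$ to finite measures on fields on $R_0$, with the following property for both $i=0$ and $i=1$. Sample $\phi$ from $\mathrm{LF}_{\Sigma_{i1}}$, keep the field on $L_i$, and replace the field on $R_1$ by a sample from $\mathsf k(\phi|_{\mathcal C},\cdot)$. The result has law $\mathrm{LF}_{\Sigma_{i0}}$. The kernel does not depend on $L_0$.*

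*Proof.* Use the scalar form, and let $\mathbb P_{ij}$ be the centred Gaussian law with covariance $2\pi D_{ij}^{-1}$. Then
$$e^{-|\mathrm{av}\,\phi|^2/4\pi}\,\mathrm{FF}_{\Sigma_{ij}}=(\det D_{ij})^{-1/2}\,\mathbb P_{ij}.$$
If av is replaced by the orthogonal projection onto locally constant functions, this is immediate from the normalization of FF. The stated identity then follows from (3.1) and a finite-dimensional Gaussian integral.

Under $\mathbb P_{ij}$, the trace $f=\phi|_{\mathcal C}$ is Gaussian with Cameron–Martin form $N_{ij}/2\pi$. Given $f$, the fields on the two pieces are independent, and each conditional law depends only on its own piece.

Compare the laws of $f$ under $(\det D_{ij})^{-1/2}\mathbb P_{ij}$ for $j=0$ and $j=1$. Their Radon–Nikodym derivative is
$$W(f)=\Big(\frac{\det D_{i1}}{\det D_{i0}}\det(N_{i1}^{-1}N_{i0})\Big)^{1/2}\exp\Big(-\frac1{4\pi}\big\langle(N_{R_0}-N_{R_1})f,f\big\rangle\Big).$$
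By Lemma 3, $W$ is defined on distributions and does not depend on $i$.

To recover LF, multiply by $e^{|\mathrm{av}\,\phi|^2/4\pi}$, by the curvature weight, and by the insertions. The curvature vanishes near $\mathcal C$, so these weights split into a factor on $L_i$ and a factor on $R_j$.

Let $\mathsf a_j(f,\cdot)$ be the conditional Gaussian law on $R_j$ multiplied by its factor. It does not depend on $i$. Its mass is positive. It is also finite, because on a component meeting $\mathcal C$ it is a finite multiple of a shifted free field with Dirichlet conditions on $\mathcal C$. Take
$$\mathsf k(f,\cdot)=W(f)\,\frac{\mathsf a_0(f,\cdot)}{|\mathsf a_1(f,\cdot)|}.$$
This has the required property. ∎

The finiteness in Lemma 4 presumes that every component of $R_0$ and $R_1$ meets $\mathcal C$. In our application this always holds for $R_1$. Any other component of $R_0$ contributes its own independent Liouville field as a factor of $\mathsf k$. The kernel is then $\sigma$-finite, and the lemma is otherwise unchanged.

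### 3.3 The ghost measure

Now use the form on vector fields, and put $\hat\partial v=(\bar\partial v,\mathrm{av}\,v)$, so that $D_{ij}=\hat\partial^*\hat\partial$.

Take a chart at each $\Sigma_{ij}$ whose differentials $\mu^{ij}_s$, $s\in\mathbb R^{d_j}$, are supported in the interior of $R_j$ and away from the disks around the marks. Let $\rho_{ij}$ be the density of gh in this chart at $\Sigma_{ij}$.

The space $\operatorname{coker}\hat\partial$ fits into the sequence (2.1) in place of $T\mathcal M$. On differentials vanishing on the disks, the map $[\mu]\mapsto[(\mu,0)]$ intertwines the two sequences up to sign. It therefore identifies $T\mathcal M$ with $\operatorname{coker}\hat\partial$.

Let $G_{ij}$ be the Gram matrix of the chart basis in the quotient norm of $\operatorname{coker}\hat\partial$. Then
$$\rho_{ij}^2=\det D_{ij}\cdot\det G_{ij}.\tag{3.2}$$
To check this, factor $\hat\partial=P\circ(\mathrm{id}_{\ker\bar\partial}\oplus\bar\partial)$, where
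$$P(v,\mu)=(\mu,\ \mathrm{av}\,v+\mathrm{av}\,\bar\partial^{-1}\mu)\qquad\text{on }\ker\bar\partial\oplus\operatorname{ran}\bar\partial .$$
By (3.1), $\det D_{ij}=\det'(\bar\partial^*\bar\partial)\det(P^*P)$. The map $P$ is the orthogonal sum of an identity map and a finite-dimensional block triangular map. Hence $\det(P^*P)^{1/2}$ times the quotient volume is the volume induced by (2.1). This proves (3.2).

For a piece $Y$, define the Hilbert space
$$\mathcal B_Y=\Big(L^2(Y)\oplus\bigoplus_{z_k\in Y}T_{z_k}Y\Big)\Big/\{\hat\partial v:\ v|_{\mathcal C}=0\},$$
where $L^2(Y)$ consists of Beltrami differentials. Let $q_Yf\in\mathcal B_Y$ be the class of $\hat\partial v$, for any extension $v$ of $f\in\mathcal H$. Then $N_Y=q_Y^*q_Y$. The space $\mathcal L_i=\ker q_{L_i}$ consists of the traces of holomorphic $H^1$ vector fields on $L_i$. We identify such fields with their traces.

The map $(v,s)\mapsto\hat\partial v+(\mu^{ij}_s,0)$ is an isomorphism on $\Sigma_{ij}$. Dividing out the fields that vanish on $\mathcal C$ gives an isomorphism
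$$M_{ij}:\mathcal H\oplus\mathbb R^{d_j}\to\mathcal B_{L_i}\oplus\mathcal B_{R_j},\qquad M_{ij}(f,s)=\big(q_{L_i}f,\ q_{R_j}f+[\mu_s^{ij}]\big).$$
It restricts to an isomorphism $p_{ij}:\mathcal L_i\oplus\mathbb R^{d_j}\to\mathcal B_{R_j}$.

Define an operator $\Theta$ on $\mathcal L_0\oplus\mathbb R^{d_0}\oplus\mathbb R^{d_1}$ by $\Theta(v,s_{00},s_{11})=(\tilde v,s_{10},s_{01})$, where $v'\in\mathcal L_1$ and the outputs are determined by
$$p_{00}(v,s_{00})=p_{10}(v',s_{10}),\qquad p_{11}(v',s_{11})=p_{01}(\tilde v,s_{01}).\tag{3.3}$$
This operator will be the derivative of our surgery.

**Lemma 5.** *$\Theta-I$ is trace class, and $|\det\Theta|=[\rho]$.*

*Proof.* **Reduction to common bases.** Any other choice of $\mu^{ij}$ has the form $\mu^{ij}_{\mathsf As}+\bar\partial(\mathsf Bs)$, by (T1). It multiplies $\rho_{ij}$ by $|\det\mathsf A|$. It also composes $p_{ij}$ with $(v,s)\mapsto(v+\mathsf Bs,\mathsf As)$, a finite-rank perturbation of the identity with determinant $\det\mathsf A$. So the assertion does not depend on the bases.

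By (T1), a generic $d_j$-tuple of differentials supported in $R_j$ is a basis for both $\Sigma_{0j}$ and $\Sigma_{1j}$. We may therefore assume $\mu^{0j}=\mu^{1j}=\mu^j$.

**Two graph operators.** Put
$$\mathcal R_j=\{f\in\mathcal H:\ q_{R_j}f+[\mu^j_s]=0\text{ for some }s\}.$$
Since $M_{ij}$ is an isomorphism, $\mathcal R_j$ is closed and $q_{L_i}$ maps it isomorphically onto $\mathcal B_{L_i}$. Hence $\mathcal H=\mathcal L_i\oplus\mathcal R_j$ for all $i,j$. So there are bounded operators $\alpha:\mathcal L_1\to\mathcal R_1$ and $\beta:\mathcal R_1\to\mathcal L_1$ with
$$\mathcal L_0=\{l+\alpha l:\ l\in\mathcal L_1\},\qquad \mathcal R_0=\{f+\beta f:\ f\in\mathcal R_1\}.$$
For $l\in\mathcal L_1$,
$$\|\alpha l\|^2\asymp\|q_{L_0}\alpha l\|^2=\|q_{L_0}l\|^2=\langle(N_{L_0}-N_{L_1})l,l\rangle .$$
By Lemma 3, the singular values of $\alpha$ decay exponentially. Thus $\alpha$ is trace class.

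**The determinant of $\Theta$.** In (3.3) we have $v-v'\in\mathcal R_0$ and $v'-\tilde v\in\mathcal R_1$. The differences $s_{10}-s_{00}$ and $s_{01}-s_{11}$ depend only on $v$. If $v=l+\alpha l$, then $v'=(I-\beta\alpha)l$ and $\tilde v=v'+\alpha v'$. So $\Theta-I$ is trace class and
$$\det\Theta=\det(I-\beta\alpha).$$

**The ratio of densities.** The Schur complement of $N_{ij}$ in $M_{ij}^*M_{ij}$ is $G_{ij}$. Hence, with $X_j=M_{0j}M_{1j}^{-1}$,
$$\det(X_j^*X_j)=\det(N_{1j}^{-1}N_{0j})\,\frac{\det G_{0j}}{\det G_{1j}}.$$
By (3.2) and Lemma 3, $[\rho]^2=\det(X_0^*X_0)/\det(X_1^*X_1)$.

The second components of $M_{0j}$ and $M_{1j}$ agree. Therefore
$$X_j=\begin{pmatrix}x_j&y_j\\0&I\end{pmatrix},\qquad x_jq_{L_1}f=q_{L_0}f\quad(f\in\mathcal R_j).$$
Since $X_j^*X_j-I$ is trace class and $x_j$ is invertible, both $x_j^*x_j-I$ and $y_j$ are trace class. Triangular factorization gives $\det(X_j^*X_j)=\det(x_j^*x_j)$.

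For $f\in\mathcal R_1$,
$$x_0q_{L_1}f=x_0q_{L_1}(f+\beta f)=q_{L_0}(f+\beta f)=q_{L_0}(f-\alpha\beta f)=x_1q_{L_1}(I-\alpha\beta)f .$$
So $x_1^{-1}x_0$ is conjugate to $I-\alpha\beta$. It follows that $[\rho]^2=\det(I-\alpha\beta)^2=\det(I-\beta\alpha)^2$. ∎

## 4. A change-of-variables inequality for the SLE loop

Let $\mathcal J$ be the space of loops in $\mathbb C$, with the uniform distance modulo reparametrization. On $\mathbb R^d\times\mathcal J$ put $m=d\tau\otimes\mathrm{SLE}$.

Fix bounded domains $B^-\Subset B\Subset B^+$. Let $A^2$ denote the Bergman space, and put
$$E=\mathbb R^d\oplus A^2(B),\qquad E^+=\mathbb R^d\oplus A^2(B^+).$$
The restriction map $E^+\to E$ is trace class. We suppress it in the notation.

Let $\mathcal O\subset E$ be the open set of $e=(s,\Phi)$ such that $\Phi$ is univalent near $\overline{B^-}$. For $e\in\mathcal O$ and $\eta\subset B^-$, put
$$e\cdot(\tau,\eta)=(\tau+s,\Phi(\eta)).$$
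By conformal restriction, a fixed $e$ pushes $m$ forward to $r(e,y)\,m(dy)$ on its image. Here, for $y=(\tilde\tau,\tilde\eta)$ and any thin collar $\tilde A$ of $\tilde\eta$,
$$r(e,y)=\exp\frac c2\Big(\Lambda_{\hat{\mathbb C}}(\tilde\eta,\tilde A)-\Lambda_{\hat{\mathbb C}}(\Phi^{-1}\tilde\eta,\Phi^{-1}\tilde A)\Big).\tag{4.1}$$

For fixed $y$, this is continuous in $e$. Indeed, a small change of $\Phi$ moves $\Phi^{-1}\tilde A$ by a conformal map that extends to a diffeomorphism of the sphere $C^\infty$-close to the identity. The determinants in (2.4) are continuous under smooth changes of metric.

The next lemma allows $e$ to depend on the point being moved.

**Lemma 6.** *Let $\Omega\subset\mathbb R^d\times\{\eta\subset B^-\}$ be Borel with $m(\Omega)<\infty$. Let $u:\Omega\to E^+$ be Borel with values in $\mathcal O$, and suppose that $Tx=u(x)\cdot x$ is injective. Assume the following for each $x\in\Omega$, with $y=Tx$ and $e_0=u(x)$.*

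1. *For $e\in E$ near $e_0$ we have $e^{-1}y\in\Omega$, and $\Psi(e)=u(e^{-1}y)$ is a $C^1$ map into $E^+$.*
2. *The trace-class operator $K_x=D\Psi(e_0)$ on $E$ satisfies $\det(I-K_x)\ne0$.*

*Then on $T\Omega$,*
$$T_*(m|_\Omega)(dy)\ \ge\ \frac{r(u(x),y)}{|\det(I-K_x)|}\,m(dy),\qquad x=T^{-1}y .$$

*Proof.* Let $\Pi_n$ be the orthogonal projections onto increasing finite-dimensional subspaces $E_n$ whose union is dense in $E$. Let $\delta_\varepsilon$ be the uniform probability density on the $\varepsilon$-ball of $E_n$. For bounded continuous $F\ge0$, put
$$I_{n,\varepsilon}=\int_\Omega\int_{E_n\cap\mathcal O}F(e\cdot x)\,\delta_\varepsilon(e-\Pi_nu(x))\,de\,m(dx).$$
The inner integral is at most $\sup F$. It tends to $F(Tx)$ as $\varepsilon\to0$ and then $n\to\infty$. Hence
$$\limsup_n\limsup_\varepsilon I_{n,\varepsilon}\le\int_\Omega F(Tx)\,m(dx).\tag{4.2}$$

Now substitute $y=e\cdot x$ for each fixed $e$. By Tonelli's theorem,
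$$I_{n,\varepsilon}=\int F(y)\int_{\{e\in E_n\cap\mathcal O:\ e^{-1}y\in\Omega\}}r(e,y)\,\delta_\varepsilon\big(e-\Pi_nu(e^{-1}y)\big)\,de\;m(dy).\tag{4.3}$$

Fix $y=Tx$, and consider the maps $e\mapsto e-\Pi_n\Psi(e)$ near $e_0$. Their values at $e_0$ tend to zero. Their derivatives are equicontinuous at $e_0$, and converge there in norm to the invertible operator $I-K_x$. By the contraction principle, for large $n$ they have zeros $e_n\to e_0$. These zeros necessarily lie in $E_n$.

The Jacobian on $E_n$ at $e_n$ equals $\det(I-\Pi_nD\Psi(e_n))$. Since $D\Psi$ is continuous into $E^+$ and $E^+\to E$ is trace class, $\Pi_nD\Psi(e_n)\to K_x$ in trace norm. So these Jacobians tend to $\det(I-K_x)$.

In the inner integral of (4.3), keep only a neighbourhood of $e_n$ and apply the finite-dimensional change of variables. This shows that its $\liminf_n\liminf_\varepsilon$ is at least $r(e_0,y)/|\det(I-K_x)|$.

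Fatou's lemma and (4.2) now give the claimed inequality tested against $F$. Taking $F=1$ shows that both measures are finite. The inequality then extends to Borel sets by regularity. ∎

## 5. The cut surface and the welding homeomorphism

Consider two marked surfaces $S_0,S_1$, each with an oriented simple closed curve, and let $S_0',S_1'$ be the cut surfaces. Assume that all four have enough marks.

For $j=0,1$, fix a chart $(\Sigma'_j(t))_{t\in U_j}$ of the moduli space of $S'_j$. Choose disjoint conformal boundary neighbourhoods
$$\{e^{-2\delta}<|z|\le1\}\ \text{ at }\partial_+,\qquad\{1\le|z|<e^{2\delta}\}\ \text{ at }\partial_- ,$$
independent of $t$ and away from the marks. We call them the *bands*, and we use the same $\delta$ for both values of $j$. Choose metrics on $\Sigma_j'(t)$ equal to $|dz|^2/|z|^2$ on the bands.

Let $\mathcal W$ be the set of circle homeomorphisms that are welding homeomorphisms of loops in $\hat{\mathbb C}$. For $h\in\mathcal W$, glue $z\in\partial_+$ to $h(z)\in\partial_-$. The bands become a Riemann surface, namely a neighbourhood of the corresponding loop in $\hat{\mathbb C}$. So we obtain a Riemann surface $\Sigma_j(t,h)$ with a loop.

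The pairs $(t,h)\in U_j\times\mathcal W$ parametrize bijectively the loop-decorated marked surfaces whose cut surface lies in the chart. Injectivity holds because the cut surface has no automorphisms. For surjectivity, replace the parts beyond the bands by two disks and uniformize; this shows that the gluing map lies in $\mathcal W$. Removability shows that the gluing map determines the complex structure across the loop.

For $0<\varepsilon\le\delta$, define the following pieces.

- $L_1$ is the part $\{|\log|z||\le\varepsilon\}$ of the two bands.
- $L_0$ is the annulus obtained by gluing $L_1$ with $h$.
- $R_j$ is the closure of the rest of $\Sigma'_j(t_j)$.

In the notation of Section 3,
$$\Sigma_{0j}=\Sigma_j(t_j,h),\qquad \Sigma_{1j}=\Sigma'_j(t_j).$$

On the glued bands, choose a smooth conformal metric $g_h$ that depends only on $h$, measurably, and equals $|dz|^2/|z|^2$ for $|\log|z||\ge\delta/2$. Together with the metric of $\Sigma_j'(t)$, it gives a metric on $\Sigma_j(t,h)$. Using these metrics, define a measure on $U_j\times\mathcal W$ by
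$$\lambda_j=\frac{Z(\Sigma)}{Z(\Sigma_\eta)}\;\mathrm{gh}(d\Sigma)\;\mathrm{SLE}_\Sigma(d\eta).$$

**Proposition 7.** *On $U_0\times U_1\times\mathcal W$,*
$$\lambda_0(dt_0,dh)\,\mathrm{gh}(dt_1)=\lambda_1(dt_1,dh)\,\mathrm{gh}(dt_0).\tag{5.1}$$
*Consequently there is one $\sigma$-finite measure $\nu$ on $\mathcal W$ such that $\lambda_j=\mathrm{gh}(dt)\,\nu(dh)$ for both $j=0$ and $j=1$.*

*Proof.* The two surfaces play symmetric roles, so it suffices to prove "$\ge$" in (5.1).

**Step 1: coordinates.** A *loop chart* for $S_j$ is a chart $(J_\tau)$ together with an annulus $A_j$, away from the marks, on which $J_\tau$ is constant. Identify $A_j$ with a round annulus in $\mathbb C$. The pairs $(\tau,\eta)$, with $\eta$ essential in $A_j$, are coordinates for loop-decorated surfaces.

By (T1) and (T2), loop charts form an open cover of the separable metrizable space of such surfaces. So countably many suffice. Fix one for each $j$.

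If both surfaces $\Sigma_j(t_j,h)$ lie in these loop charts, the point $(t_0,t_1,h)$ has two sets of coordinates in $\mathbb R^{d_0+d_1}\times\mathcal J$:
$$x=(\tau_0,t_1,\eta_0),\qquad y=(t_0,\tau_1,\eta_1).$$
Let $T$ be the injective map $x\mapsto y$. The identity map of the glued bands, read in $A_0$ and $A_1$, is a conformal map $\Phi_x$ near $\eta_0$, and $\Phi_x(\eta_0)=\eta_1$. Thus $Tx=u(x)\cdot x$, where
$$u(x)=\big((t_0-\tau_0,\ \tau_1-t_1),\ \Phi_x\big).$$

Take domains $B^-\Subset B\Subset B^+\Subset A_0$ that are finite unions of rational disks. Let $\Omega$ be the set of points $x$ as above such that:

- $\eta_0\subset B^-$;
- $\overline{B^+}$ lies in the glued bands, and $\Phi_x(\overline{B^+})\subset A_1$;
- $\overline B\subset\operatorname{int}L_0$ and $L_0\subset B^+$ for some $\varepsilon\le\delta$.

Each $\Omega$ has finite $m$-measure, and these countably many sets cover all the points $x$. We verify the hypotheses of Lemma 6 for one of them.

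**Step 2: smoothness.** Fix $x\in\Omega$, and put $y=Tx$ and $e_0=u(x)$. For $e=(s,\Phi)$ near $e_0$, write
$$x_e=e^{-1}y=(\tau_{0,e},\,t_{1,e},\,w_e(\eta_0)),\qquad w_e=\Phi^{-1}\circ\Phi_x\ \text{ near }\eta_0 .$$
Using a cutoff, extend $w_e$ to a smooth family of diffeomorphisms of $\Sigma_{00}$ that are the identity outside $A_0$, with $w_{e_0}=\mathrm{id}$. We compute $Tx_e$ in four stages.

1. Put $J_e=w_e^*J_{\tau_{0,e}}$. This is independent of $e$ near the loop, so it is also a smooth family of complex structures on the cut surface $\Sigma_{10}$.
2. By (T2), there are isomorphisms $w'_e:(\Sigma_{10},J_e)\to\Sigma'_0(t_{0,e})$.
3. Fix slightly narrower closed bands whose gluing contains $\overline{B^+}$ in its interior. On them $w_e'$ takes values in the bands, so it can be read in $\Sigma_{11}$. Extend it by a cutoff to diffeomorphisms $w_e''$ of $\Sigma_{11}$ that are the identity outside the bands. Put $\tilde J_e=(w_e'')^*J_{t_{1,e}}$.
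4. On the narrower bands $\tilde J_e=J_e$. So $\tilde J_e$ is independent of $e$ near $\partial_\pm$ and defines a complex structure on $\Sigma_{01}$. By (T2), $\tilde J_e=\tilde w_e^*J_{\tau_{1,e}}$ for a smooth family $\tilde w_e$.

The decorated surfaces $(\Sigma_{00},J_e)$ and $(\Sigma_{01},\tilde J_e)$ have cut moduli $t_{0,e}$ and $t_{1,e}$. They have the same welding homeomorphism, because $w_e'=w_e''$ on $\partial_\pm$. Therefore
$$Tx_e=(t_{0,e},\,\tau_{1,e},\,\tilde w_e(\eta_1)),\qquad \Phi_{x_e}=\tilde w_e\circ\Phi_x\circ w_e^{-1}\ \text{ near }\overline{B^+}.\tag{5.2}$$

By continuity, $x_e\in\Omega$ for $e$ near $e_0$. The map $\Phi_{x_e}$ is holomorphic and, by (5.2), jointly smooth in $e$ and the point near $\overline{B^+}$. So $e\mapsto u(x_e)$ is $C^1$ into $E^+$. This is hypothesis 1.

**Step 3: the Jacobian.** Identify a variation $\dot\Phi$ with the vector field $\dot\Phi/\Phi_x'$, which equals $-\dot w$ near $\eta_0$. Identify the two copies of $L_0$ by $\Phi_x$. Differentiating (5.2) at $e_0$ gives
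$$(I-K_x)(\dot w,\dot\tau_0,\dot t_1)=(\dot{\tilde w},\dot t_0,\dot\tau_1).$$

Suppose first that $\dot\Phi$ is holomorphic on a neighbourhood of $L_0$. Along the corresponding line in $E$, we can choose the first cutoff in Step 2 so that $w_e$ is conformal near $L_0$. Then $J_e$ and $\tilde J_e$ vary only in $R_0$ and $R_1$.

Computing the first variation of each of them in two ways, (T2) gives
$$\bar\partial\dot w+\mu^{00}_{\dot\tau_0}=\bar\partial\dot w'+\mu^{10}_{\dot t_0},\qquad \bar\partial\dot w''+\mu^{11}_{\dot t_1}=\bar\partial\dot{\tilde w}+\mu^{01}_{\dot\tau_1}.$$
The four vector fields are holomorphic on their respective pieces $L_i$, and $\dot w'=\dot w''$ on $L_1$. They vanish at the marks and are holomorphic on small disks around them, so their averages vanish.

Taking classes in $\mathcal B_{R_0}$ and $\mathcal B_{R_1}$, we obtain exactly the equations (3.3). So $I-K_x$ agrees with $\Theta$ on these variations. They are dense in $\mathcal L_0\oplus\mathbb R^{d_0+d_1}$ by Laurent expansion, since $L_0$ is an annulus with analytic boundary.

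The operator $K_x$ takes values in $E^+$. It therefore factors as $K_x=\iota K'$, where $K':E\to\mathcal L_0\oplus\mathbb R^{d_0+d_1}$ is bounded and $\iota$ is the trace-class restriction to $E$. We have shown that $\Theta=I-K'\iota$. Hence $\det(I-K_x)=\det\Theta$.

By (2.2), a change of $g_h$ multiplies $\rho_{00}$ and $\rho_{01}$ by the same factor. The same is true of $Z(\Sigma_{00})$ and $Z(\Sigma_{01})$. So, when computing ratios at the point $x$, we may assume that $g_h=|dz|^2/|z|^2$ outside a compact subset of $\operatorname{int}L_0$. Lemma 5 then applies and gives
$$|\det(I-K_x)|=\frac{\rho_{00}\rho_{11}}{\rho_{10}\rho_{01}}\ne0.\tag{5.3}$$
This is hypothesis 2.

**Step 4: comparison of densities.** With respect to $m$, the left side of (5.1) has density $\rho_{00}\rho_{11}\sigma_0$ in the coordinates $x$. The right side has density $\rho_{10}\rho_{01}\sigma_1$ in the coordinates $y$. Here, by (2.4)–(2.6),
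$$\sigma_j=\frac{Z(\Sigma_{0j})}{Z(\Sigma_{1j})}\,\frac{d\,\mathrm{SLE}_{\Sigma_{0j}}}{d\,\mathrm{SLE}}(\eta_j)=\frac{Z(L_0)}{Z(L_1)}\exp\Big(\frac c2\Lambda_{\hat{\mathbb C}}(\eta_j,L_0^{(j)})\Big),$$
where $L_0^{(j)}$ is the copy of $L_0$ in $A_j$. By (4.1), $\sigma_1/\sigma_0=r(u(x),y)$.

Lemma 6 and (5.3) now give
$$T_*\big(\rho_{00}\rho_{11}\sigma_0\,m|_\Omega\big)\ \ge\ \rho_{10}\rho_{01}\sigma_1\,m|_{T\Omega}.$$
Countably many such sets cover $U_0\times U_1\times\mathcal W$. This proves "$\ge$", and hence (5.1).

For the last assertion, take $\nu(dh)=\lambda_1(U_1,dh)/\mathrm{gh}(U_1)$. It is $\sigma$-finite because $\lambda_1$ is. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Let $S_0=S$ with the curve $\Gamma$, and put enough marks on each component of $S'$. Let $S_1$ be the sphere with a curve and two marks on each side of it.

It suffices to prove the marked identity for $S_0$. Indeed, dividing by the appropriate powers of the quantum areas of the components of the cut surface, and forgetting the marks, gives the theorem. We may also restrict the cut surface to one of countably many charts $U_0$.

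Use the notation of Section 5 with $\varepsilon=\delta$. A marked loop-decorated quantum surface is described by $(t,h,\phi)$, where $\phi$ is the field read on $\Sigma_j'(t)$ by the usual change of metric.

Since (2.2) holds pointwise, we may compute $\mathrm{QG}_{S_j,n}\otimes\mathrm{SLE}$ with the metrics of Section 5, although they depend on the loop. By Proposition 7, the left side of the marked identity for $S_j$ is
$$\mathrm{gh}(dt)\,Z(\Sigma'_j(t))\;\nu(dh)\,\mathrm{LF}_{\Sigma_j(t,h)}(d\phi).$$
By definition, the right side is $C_\gamma$ times
$$\mathrm{gh}(dt)\,Z(\Sigma'_j(t))\;\mathrm{LF}^{b=0}_{\Sigma'_j(t)}(d\phi)\,\mathrm{Unif}(dh\mid\phi).$$
These measures are $\sigma$-finite. So the identity for $S_j$ is equivalent to
$$\nu(dh)\,\mathrm{LF}_{\Sigma_j(t,h)}(d\phi)=C_\gamma\,\mathrm{LF}^{b=0}_{\Sigma'_j(t)}(d\phi)\,\mathrm{Unif}(dh\mid\phi)\tag{6.1}$$
for almost every $t\in U_j$.

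By Theorem A and (2.3), the theorem holds for the sphere with some constant. We define $C_\gamma$ to be that constant. Thus (6.1) holds for $j=1$ and some $t_1\in U_1$.

Fix any $t_0\in U_0$, and let $\mathsf k$ be the kernel of Lemma 4 for the pieces $R_0,R_1$ at $t_0,t_1$. It does not depend on $L_0$, hence not on $h$. The metrics of the cut and uncut surfaces agree near $R_j$, so $\mathsf k$ commutes with the change of metric. Apply $\mathsf k$ to both sides of (6.1) for $j=1$.

On the left, Lemma 4 with $i=0$ turns $\mathrm{LF}_{\Sigma_1(t_1,h)}$ into $\mathrm{LF}_{\Sigma_0(t_0,h)}$ for every $h$.

On the right, choose $\psi$ in (2.7) with support in $L_1\setminus\mathcal C$. The density $p$ is then the same for both surfaces. The quantities $a$, $b$ and $\mathrm{Unif}(dh\mid\phi)$ depend only on the field in $L_1$. Adding a multiple of $\psi$ changes neither the trace on $\mathcal C$ nor the field on $R_j$. So (2.7) and the sampling of $h$ both commute with $\mathsf k$. By Lemma 4 with $i=1$, the right side becomes
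$$C_\gamma\,\mathrm{LF}^{b=0}_{\Sigma'_0(t_0)}(d\phi)\,\mathrm{Unif}(dh\mid\phi).$$

This proves (6.1) for $j=0$ and every $t_0\in U_0$, with the same constant. The left side is carried by $\{h\in\mathcal W\}$, so the right side is too. Hence the welding exists almost everywhere, and it is unique by removability. ∎

**Proof of Corollary 2.** Suppose some pairs of boundary circles of $S$ are given. They lie in $R_0$. Apply (2.7) for these pairs to both sides of (6.1), with functions $\psi$ supported in $R_0\setminus\mathcal C$. The operation is the same on both sides. So Theorem 1 remains true when the lengths within each given pair are matched.

Now apply Theorem 1 to $\Gamma_1$. Apply the version just proved to $\Gamma_2$ in the cut surface, with the two sides of $\Gamma_1$ matched, and continue in this way. Each step contributes one factor $C_\gamma\,\ell_i\,d\ell_i$ and one independent uniform twist. ∎
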